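\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\numberwithin{equation}{section}

\begin{document}

\title{Sylow $2$-subgroups of the class groups of monogenic cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

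\begin{abstract}
We prove that at least $1/12$ of the totally real monogenized cubic fields, ordered by height, have $2$-class group isomorphic to $\Z/2\Z$ or $(\Z/2\Z)^2$. Among complex monogenized cubic fields, at least $1/2$ have no ideal class of order $4$, and at least $1/3$ have class number not divisible by $4$. The moment theorems of Bhargava, Hanke, and Shankar and of Bhargava, Shankar, and Swaminathan concern only the $2$-rank, and they leave open the possibility that every nontrivial $2$-group occurs with density zero. We exclude this for totally real fields by showing that a self-linking symbol, attached to the unramified quadratic extensions of the cubic field, takes its two values equally often. To do so, we express the symbol as a Jacobi symbol in the coefficients of a binary quartic form and apply the Burgess bound.
\end{abstract}

\maketitle

\section{Introduction}
How the class group varies in a family of number fields is one of the basic questions of arithmetic statistics. The heuristics of Cohen and Lenstra \cite{CL} and Cohen and Martinet \cite{CM}, adjusted for roots of unity by Malle \cite{Malle}, predict that at a prime $p$ unaffected by genus theory the Sylow $p$-subgroup has a limiting distribution. For example, every finite abelian $2$-group should be the $2$-class group of a positive proportion of cubic fields.

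Most of the evidence comes from averages of $p$-torsion. Davenport and Heilbronn \cite{DH} found the mean size of the $3$-torsion for quadratic fields, and Bhargava \cite{Bha05} found the mean size of the $2$-torsion for cubic fields. The latter result was extended to narrow class groups by Bhargava and Varma \cite{BV}, and Ho, Shankar, and Varma \cite{HSV} treated fields defined by binary forms of odd degree. These averages imply that the Sylow subgroup is often trivial. Much more is known at the primes where genus theory does intervene, as in the work of Fouvry and Kl\"uners \cite{FK} and Smith \cite{Smith} on the $2$-class groups of quadratic fields, but those methods start from the classes that genus theory supplies.

Turning to cubic fields whose ring of integers has a single generator, Bhargava, Hanke, and Shankar \cite{BHS} showed that the mean size of $\Cl(K)[2]$ is $3/2$ for totally real fields and $2$ for complex fields. Higher degrees were studied by Siad \cite{Siad}. More recently, Bhargava, Shankar, and Swaminathan \cite{BSS} bounded the corresponding second moments by $3$ and $6$. It follows that a positive proportion of these fields have even class number.

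All of these results on cubic fields are statements about the $2$-rank, and they give no bound for the order of a nontrivial $2$-class group. They are consistent with the $2$-class group being cyclic of order tending to infinity whenever it is nontrivial. For complex monogenic fields, where the mean is exactly $2$, they even allow this to happen for almost every field. It has therefore been an open problem to show that some nontrivial $2$-group occurs with positive upper density, and, in the complex case, that any $2$-group does. The obvious approach would be to count classes of order $4$, for which we know of no parametrization.

In this article, we answer the first question for totally real monogenic fields and the second for complex ones. A \emph{monogenized cubic field} is a pair $(K,\alpha)$, where $K$ is a cubic field and $\cO_K=\Z[\alpha]$. Two pairs are identified if some isomorphism $K\to K'$ sends $\alpha$ into $\alpha'+\Z$. If $t^3+g_2t^2+g_1t+g_0$ is the minimal polynomial of $\alpha$, we put
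\[
I=g_2^2-3g_1,\qquad J=-2g_2^3+9g_2g_1-27g_0,\qquad H(K,\alpha)=\max\{|I|^3,J^2/4\},
\]
and we consider the families
\begin{equation}\label{family}
\cF^{\pm}(X):=\{(K,\alpha):\ \pm\operatorname{disc}(K)>0,\ H(K,\alpha)<X\}.
\end{equation}
We write $\langle\,\cdot\,\rangle_{\cF^\pm(X)}$ for the average over $\cF^\pm(X)$. A property holds for \emph{at least $\eta$} of the fields if the limit inferior of its frequency, as $X\to\infty$, is at least $\eta$.

Our main results are the following.

\begin{theorem}\label{thm-real}
Order the totally real monogenized cubic fields by height.
\begin{itemize}
\item[(i)] For at least $1/12$ of them, $\Cl(K)[2^\infty]$ is isomorphic to $\Z/2\Z$ or $(\Z/2\Z)^2$.
\item[(ii)] For at least $3/4$ of them, $\Cl(K)[2^\infty]\cong(\Z/2\Z)^\rho$ with $\rho\leq 2$.
\item[(iii)] For at least $2/3$ of them, the class number is not divisible by $4$.
\end{itemize}
\end{theorem}

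\begin{theorem}\label{thm-complex}
Order the complex monogenized cubic fields by height.
\begin{itemize}
\item[(i)] For at least $2/15$ of them, $\Z/2\Z$ is a direct factor of $\Cl(K)$.
\item[(ii)] For at least $1/2$ of them, $\Cl(K)[2^\infty]\cong(\Z/2\Z)^\rho$ with $\rho\leq 2$.
\item[(iii)] For at least $1/3$ of them, the class number is not divisible by $4$.
\end{itemize}
\end{theorem}

For comparison, the moments in \cite{BHS,BSS} give the proportion $1/2$ in parts (ii) and (iii) of Theorem \ref{thm-real}, and no positive proportion in the other four statements.

\begin{remark}
By Theorem \ref{thm-real}(i), at least one of $\Z/2\Z$ and $(\Z/2\Z)^2$ occurs with upper density at least $1/24$. We expect both to have positive density, but our argument does not decide which one does. See Remark \ref{tie}.
\end{remark}

Both theorems rest on an equidistribution result. Let $K$ be a number field and let $\chi:\Cl(K)\to\{\pm1\}$ be a character. By class field theory, $\chi$ corresponds to an extension $K(\sqrt{\delta})$ which is unramified at every place, so $(\delta)=\fa^2$ for a fractional ideal $\fa$. The class $\kappa(\chi)\in\Cl(K)[2]$ of $\fa$ depends only on $\chi$, and we define the \emph{self-linking symbol}
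\begin{equation}\label{symbol}
s(\chi):=\chi(\kappa(\chi))\in\{\pm1\}.
\end{equation}

\begin{theorem}\label{thm-symbol}
For either sign, as $X\to\infty$ we have
\[
\Big\langle\sum_{\chi\neq 1}s(\chi)\Big\rangle_{\cF^\pm(X)}\longrightarrow 0,
\]
where $\chi$ runs over the characters of order $2$ of $\Cl(K)$.
\end{theorem}

This also has a consequence for units. Here too the mean value in \cite{BHS} gives the proportion $1/2$.

\begin{corollary}\label{cor-units}
At least $3/4$ of the totally real monogenized cubic fields contain a unit which is neither totally positive nor totally negative.
\end{corollary}

The symbol \eqref{symbol} is not new. It is the analogue of the self-linking number of a $2$-torsion class on a $3$-manifold, and it appears in the formula of Bleher, Chinburg, Greenberg, Kakde, Pappas, and Taylor \cite{BCG} for Kim's arithmetic Chern--Simons invariant \cite{Kim}. The map $\kappa$ is the $\psi$-invariant of Lipnowski, Sawin, and Tsimerman \cite{LST}, taken at the prime $2$. For other families of fields, the distribution of invariants of this kind is the subject of conjectures in \cite{LST} and in work of Sawin and Wood \cite{SW}.

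\subsection{Main ideas}
If $s(\chi)=-1$, then $\chi$ is nontrivial on a class of order $2$, so it splits off a factor $\Z/2\Z$. If $\Cl(K)$ has an element of order $4$, then some $\chi\neq1$ is trivial on all of $\Cl(K)[2]$, and $s(\chi)=1$. The symbol thus carries information about $4$-torsion, although it is a function of a quadratic character alone. Since $s$ is a quadratic form over $\F_2$, Theorem \ref{thm-symbol} combines with the known moments through a few elementary inequalities.

To prove Theorem \ref{thm-symbol}, we use the parametrization of the triples $(K,\alpha,\chi)$ by classes of integral binary quartic forms $ax^4+bx^3y+cx^2y^2+dxy^3+ey^4$. The symbol is a global invariant, so it is not enough to count forms subject to congruence conditions. We show that, apart from the contribution of a few bad primes, it equals the Jacobi symbol
\[
\leg{(b^2-4ac)^2-64a^3e}{|b^3-4abc+8a^2d|}.
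\]
The denominator does not involve $e$, and the numerator is linear in $e$. When the coefficients have size $Y$, the sum over $e$ is therefore a character sum of length $Y$ to a modulus of size $Y^3$, which lies in the Burgess range. Freezing all but one coordinate in order to turn a residue symbol into a short character sum is an idea of Friedlander, Iwaniec, Mazur, and Rubin \cite{FIMR}, who used it for the spin of prime ideals. The cusp of the fundamental domain and the sieve to maximal orders need only upper bounds, which we take from Bhargava and Shankar \cite{BS}.

\subsection{Overview of this article}
Section \ref{background} states the results that we quote. In Section \ref{sec-symbol} we relate the symbol to the structure of the class group, and in Section \ref{sec-jacobi} we compute it in terms of a quartic form. The resulting character sums are estimated in Section \ref{sec-sums}. We deduce Theorems \ref{thm-real} and \ref{thm-complex} and Corollary \ref{cor-units} from Theorem \ref{thm-symbol} in Section \ref{sec-main}, and we prove Theorem \ref{thm-symbol} in Section \ref{sec-equi}.

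\section{Background and setting}\label{background}

\subsection{Moments of the $2$-torsion}

\begin{theorem}[Bhargava--Hanke--Shankar \cite{BHS}]\label{first}
As $X\to\infty$, we have $|\cF^\pm(X)|\asymp X^{5/6}$, and
\[
\big\langle|\Cl(K)[2]|\big\rangle_{\cF^+(X)}\to\frac32,\qquad \big\langle|\Cl(K)[2]|\big\rangle_{\cF^-(X)}\to2.
\]
\end{theorem}

\begin{theorem}[Bhargava--Shankar--Swaminathan \cite{BSS}]\label{second}
We have
\[
\limsup_{X\to\infty}\big\langle|\Cl(K)[2]|^2\big\rangle_{\cF^+(X)}\leq3,\qquad \limsup_{X\to\infty}\big\langle|\Cl(K)[2]|^2\big\rangle_{\cF^-(X)}\leq6.
\]
\end{theorem}

\subsection{Binary quartic forms}
We identify
\[
f(x,y)=ax^4+bx^3y+cx^2y^2+dxy^3+ey^4
\]
with the point $(a,b,c,d,e)$. The group $\Gamma=\GL_2(\Z)/\{\pm1\}$ acts by linear substitution. It preserves
\[
I(f)=12ae-3bd+c^2,\qquad J(f)=72ace+9bcd-27ad^2-27b^2e-2c^3,
\]
and hence also the discriminant $\Delta(f)=(4I(f)^3-J(f)^2)/27$ and the height $H(f)=\max\{|I(f)|^3,J(f)^2/4\}$. The cubic resolvent of $f$ is
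\[
g_f(t)=t^3-ct^2+(bd-4ae)t-(b^2e+ad^2-4ace).
\]
Its invariants are $I(f)$ and $-J(f)$, and its discriminant is $\Delta(f)$.

We call an integral form $f$ \emph{admissible} if $f(x,1)$ is a quartic polynomial with Galois group $S_4$, it has a real root, and $\Z[t]/(g_f)$ is the maximal order of the cubic field $K_f=\Q[t]/(g_f)$. We then write $\theta_f$ for the image of $t$ in $K_f$, and we put
\begin{equation}\label{delta}
\delta_f:=4a\theta_f+b^2-4ac.
\end{equation}

\begin{proposition}\label{param}
If $f$ is admissible, then $K_f(\sqrt{\delta_f})/K_f$ is a quadratic extension unramified at every place. Let $\chi_f$ be its character. The map $f\mapsto(K_f,\theta_f,\chi_f)$ induces a bijection from the $\Gamma$-classes of admissible forms to the triples $(K,\alpha,\chi)$, where $(K,\alpha)$ is a non-Galois monogenized cubic field and $\chi$ is a character of order $2$ of $\Cl(K)$. It preserves heights and discriminants.
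\end{proposition}

\begin{proof}
This parametrization is known (see \cite{BHS}), and we recall how it arises in order to identify $\delta_f$. By Wood \cite[Theorem 1.1]{Wood}, classes of integral binary quartic forms correspond bijectively to quartic rings together with a monogenized cubic resolvent ring, and the correspondence preserves discriminants. The resolvent ring of $f$ is $\Z[t]/(g_f)$. The sign convention for its generator is immaterial, since $(K,\alpha)\mapsto(K,-\alpha)$ is a height-preserving involution.

A maximal quartic order has a unique cubic resolvent ring, which has the same discriminant \cite{Bha04}. It follows that, for a non-Galois pair $(K,\alpha)$, the classes of irreducible forms with resolvent $(\cO_K,\alpha)$ correspond to the quartic fields $L$ with resolvent field $K$ and $\operatorname{disc}(L)=\operatorname{disc}(K)$. By Heilbronn's theorem \cite{Hei} (see also \cite{Bha05,BV}), these fields correspond to the quadratic extensions of $K$ unramified at all finite primes. The extension is also unramified at infinity exactly when $L$ has a real place.

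Explicitly, let $\beta_1,\dots,\beta_4$ be the roots of $f(x,1)$, so that we may take $\theta_f=a(\beta_1\beta_2+\beta_3\beta_4)$. The quadratic extension is the fixed field of $\langle(12),(34)\rangle$. It is generated over $K_f$ by $a(\beta_1+\beta_2-\beta_3-\beta_4)$, whose square is $b^2-4a(c-\theta_f)=\delta_f$.
\end{proof}

Let $\Omega^+\subset\R^5$ be the set of forms of height less than $1$ with four distinct real roots in $\mathbb{P}^1$, and let $\Omega^-$ be the set of forms of height less than $1$ with $\Delta<0$. These sets are open. The action of $\Gamma$ on them preserves Lebesgue measure, is properly discontinuous, and is free outside a null set. As $H$ is homogeneous of degree $6$, the admissible forms with $\pm\Delta>0$ and $H<X$ are those in $Y\Omega^\pm$, where $Y=X^{1/6}$.

\begin{theorem}[Bhargava--Shankar {\cite[Theorems 2.1 and 2.13, and \S2.4]{BS}}]\label{count}
The volume $\gamma^\pm$ of $\Gamma\backslash\Omega^\pm$ is finite, and the following hold as $Y\to\infty$.
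\begin{itemize}
\item[(i)] The number of classes of irreducible integral forms in $Y\Omega^\pm$ is $(\gamma^\pm+o(1))Y^5$.
\item[(ii)] For fixed $z\geq2$, the number of these classes with $p^2\mid\Delta$ for some prime $p>z$ is at most $(C/\log z+o(1))Y^5$, where $C$ is an absolute constant.
\end{itemize}
\end{theorem}

\subsection{Character sums and sparse sets}
We use the Burgess bound \cite{Bur}, in the form of \cite[Theorem 12.6]{IK} with parameter $6$. If $r>1$ is odd and square-free, then for every real $N_0$ and every $N\geq1$,
\begin{equation}\label{burgess}
\sum_{N_0<n\leq N_0+N}\leg{n}{r}\ll_\varepsilon N^{5/6}r^{7/144+\varepsilon}.
\end{equation}

Densities in $\Z^5$ are taken with respect to the cubes $[-Y,Y]^5$. By the quantitative form of Hilbert's irreducibility theorem \cite[\S13.1]{Serre}, thin sets have density zero. This applies to the forms whose Galois group is not $S_4$, and to the points at which a given non-square polynomial takes a square value.

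Finally, we need Ekedahl's sieve \cite{Eke}, as stated in \cite[Lemma 21]{PS}. If two integer polynomials are coprime over $\Q$, then the upper density of the points at which their values have a common prime factor $p>z$ tends to $0$ as $z\to\infty$.

\section{The self-linking symbol}\label{sec-symbol}
In this section $K$ is any number field, and $\rho$ is the $2$-rank of $\Cl(K)$. Let $N_1$ and $N_{-1}$ be the numbers of characters $\chi$ of order $2$ with $s(\chi)=1$ and $s(\chi)=-1$, respectively, so that
\begin{equation}\label{total}
N_1+N_{-1}=2^\rho-1.
\end{equation}

\begin{lemma}\label{structure}
The following hold.
\begin{itemize}
\item[(i)] If $N_{-1}\geq1$, then $\Z/2\Z$ is a direct factor of $\Cl(K)$.
\item[(ii)] If $\Cl(K)$ has an element of order $4$, then $N_1\geq1$.
\item[(iii)] If $\rho\geq3$, then $N_1\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
If $s(\chi)=-1$, then $\kappa(\chi)$ has order $2$ and lies outside the kernel of $\chi$. Hence $\Cl(K)=\langle\kappa(\chi)\rangle\times\ker\chi$, which proves (i).

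In (ii), there is a character $\psi$ of order $4$. Then $\chi=\psi^2$ has order $2$ and is trivial on $\Cl(K)[2]$, so $s(\chi)=1$.

For (iii), note that $\kappa$ is a homomorphism, because multiplying two characters corresponds to multiplying their Kummer generators. Choose independent characters $\chi_1,\chi_2,\chi_3$ of order $2$. For $n\in\{0,1\}^3$ we have
\[
s(\chi_1^{n_1}\chi_2^{n_2}\chi_3^{n_3})=\prod_{i,j}\chi_i(\kappa(\chi_j))^{n_in_j}.
\]
Since $\sum_n n_in_j$ is even for all $i$ and $j$, the product of these eight values is $1$. The value at $n=0$ is $1$, so the other seven cannot all be $-1$.
\end{proof}

\section{The symbol attached to a binary quartic form}\label{sec-jacobi}
We define
\[
R(f):=b^3-4abc+8a^2d,\qquad U(f):=(b^2-4ac)^2-64a^3e.
\]
Expanding both sides verifies the polynomial identity
\begin{equation}\label{identity}
(4at+b^2-4ac)(t^2-4ae)-(bt-2ad)^2=4a\,g_f(t).
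\end{equation}

Let $f$ be admissible, and drop the subscript $f$. We draw two conclusions from \eqref{identity}. First, taking $t=\theta$ gives $\delta(\theta^2-4ae)=(b\theta-2ad)^2$. Both factors on the left are nonzero, since $a\neq0$ and $\theta$ has degree $3$. Therefore
\begin{equation}\label{generator}
K(\sqrt{\delta})=K\big(\sqrt{\theta^2-4ae}\big).
\end{equation}
Second, taking $t=t_0:=(4ac-b^2)/(4a)$ gives $g(t_0)=-R^2/(64a^3)$. As $\delta=4a(\theta-t_0)$, we get
\begin{equation}\label{norm}
N_{K/\Q}(\delta)=-64a^3g(t_0)=R^2.
\end{equation}
In particular $R\neq0$, and the integral ideal $\fa$ with $\fa^2=(\delta)$ has norm $|R|$. We factor the symbol as
\[
s(\chi_f)=\prod_p s_p(f),\qquad s_p(f):=\prod_{\fp\mid p}\chi_f(\fp)^{v_\fp(\fa)},
\]
and we note that $s_p(f)=1$ when $p\nmid R$.

\begin{lemma}\label{large}
Let $f$ be admissible, and let $p$ be a prime with $p\mid R$ and $p\nmid 2aU$. Then
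\[
s_p(f)=\leg{U}{p}^{v_p(R)}.
\]
\end{lemma}

\begin{proof}
Since $\cO_K=\Z[\theta]$, we have
\[
\cO_K/(p,\delta)\cong\F_p[t]/(g,\,4at+b^2-4ac).
\]
This ring is a quotient of $\F_p$ because $p\nmid 4a$, and it is nonzero by \eqref{norm}. So exactly one prime $\fp$ above $p$ divides $\delta$, and its residue field is $\F_p$. Comparing norms gives $v_\fp(\fa)=v_p(R)$.

From $4a\theta\equiv4ac-b^2 \pmod{\fp}$ we obtain
\[
(4a)^2(\theta^2-4ae)\equiv U\pmod{\fp}.
\]
As $p\nmid 2aU$, it follows from \eqref{generator} that $\fp$ splits in $K(\sqrt\delta)$ if and only if $U$ is a square modulo $p$. That is, $\chi_f(\fp)=\leg{U}{p}$.
\end{proof}

At the small primes we need only that $s_p$ is locally constant.

\begin{lemma}\label{small}
Let $f$ and $f'$ be admissible, and let $p$ be any prime. If $f\equiv f'\pmod{p^m}$ with $m>v_p(4R(f)^2)$, then $s_p(f)=s_p(f')$.
\end{lemma}

\begin{proof}
The hypothesis gives $v_p(R(f'))=v_p(R(f))$, so it is symmetric in $f$ and $f'$. The finite ring $A=\cO_K/p^m\cO_K=(\Z/p^m\Z)[t]/(g)$ and the image of $\delta$ in $A$ depend only on $f$ modulo $p^m$. It suffices to show that they determine $s_p(f)$.

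The local factors of $A$ are the rings $A_\fp=\cO_\fp/p^m\cO_\fp$ for $\fp\mid p$. By \eqref{norm}, $\delta$ divides $R^2$ in $\cO_K$, so
\[
v_\fp(4\delta)<v_\fp(p^m).
\]
Hence $v_\fp(\delta)=2v_\fp(\fa)$ is the length of $A_\fp/\delta A_\fp$. Moreover, if $\delta\equiv y^2\pmod{p^m\cO_\fp}$, then $y^2/\delta$ lies in $1+4\fp\cO_\fp$, and so it is a square by Hensel's lemma. Thus $\delta$ is a square in $A_\fp$ if and only if it is a square in $K_\fp$, which happens if and only if $\chi_f(\fp)=1$.
\end{proof}

\section{Sums of Jacobi symbols over boxes}\label{sec-sums}
Fix integers $z\geq2$ and $k\geq1$, and put
\begin{equation}\label{PM}
P=\prod_{p\leq z}p,\qquad M=P^{2k+1}.
\end{equation}
When $R(f)\neq0$, let $R^*=R^*(f)$ be the largest positive divisor of $R(f)$ coprime to $P$. It is odd. We call an integral form $f$ \emph{good} if $R(f)\neq0$, $(a,R^*)=1$, and $R^*$ is not a perfect square. This condition does not involve $e$. By a \emph{box} we mean a product of five bounded intervals.

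\begin{proposition}\label{box}
Let $\cB$ be a box, and let $\varphi:\Z^5\to[-1,1]$ be periodic modulo $M$. Then for $Y\geq1$,
\[
\sum_{\substack{f\in Y\cB\cap\Z^5\\ f\ \mathrm{good}}}\varphi(f)\leg{U(f)}{R^*(f)}\ll_{\cB,M,\varepsilon}Y^{5-1/48+\varepsilon}.
\]
\end{proposition}

\begin{proof}
Fix $(a,b,c,d)$ and the residue $e_0$ of $e$ modulo $M$. There are $O(Y^4)$ choices, and each one fixes $\varphi(f)$ and $R^*\ll Y^3$. Writing $e=e_0+Mj$, we have $U=U_0-64a^3Mj$ with $U_0$ fixed. The coefficient $64a^3M$ is coprime to $R^*$. So the remaining sum equals, up to sign,
\[
\sum_{n\in\mathcal{I}}\leg{n}{R^*}
\]
for some interval $\mathcal{I}$ of length $O(Y)$.

Write $R^*=rw^2$ with $r$ square-free. Then $r$ is odd, and $r>1$ since $f$ is good. By M\"obius inversion and \eqref{burgess},
\[
\sum_{n\in\mathcal{I}}\leg{n}{R^*}=\sum_{\ell\mid w}\mu(\ell)\leg{\ell}{r}\sum_{n\in\ell^{-1}\mathcal{I}}\leg{n}{r}\ll Y^{5/6}\,(Y^3)^{7/144}\,Y^\varepsilon=Y^{47/48+\varepsilon}.
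\]
Summing over $(a,b,c,d)$ and $e_0$ gives the result.
\end{proof}

\section{The proofs of Theorems \ref{thm-real} and \ref{thm-complex} and Corollary \ref{cor-units}}\label{sec-main}
In this section we assume Theorem \ref{thm-symbol}, and we keep the notation of Section \ref{sec-symbol}. Theorem \ref{thm-symbol} says that the mean of $N_1-N_{-1}$ tends to $0$. Together with \eqref{total} and Theorem \ref{first}, this gives, for $\nu=\pm1$,
\begin{equation}\label{means}
\langle N_\nu\rangle_{\cF^+(X)}\to\frac14,\qquad\langle N_\nu\rangle_{\cF^-(X)}\to\frac12.
\end{equation}
Put $W=(2^\rho-1)(2^\rho-2)=4^\rho-3\cdot2^\rho+2$. By Theorems \ref{first} and \ref{second},
\begin{equation}\label{Wmean}
\limsup_{X\to\infty}\,\langle W\rangle_{\cF^+(X)}\leq\frac12,\qquad\limsup_{X\to\infty}\,\langle W\rangle_{\cF^-(X)}\leq2.
\end{equation}

\subsection{Proof of Theorem \ref{thm-real}(i)}
Let $\mathcal{E}$ be the set of fields whose $2$-class group is $\Z/2\Z$ or $(\Z/2\Z)^2$. We claim that every field satisfies
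\begin{equation}\label{ineq1}
N_{-1}\leq\one_{\mathcal{E}}+\frac W3.
\end{equation}
This is clear if $\rho=0$. If $\rho=1$ and $N_{-1}=1$, then the $2$-class group is $\Z/2\Z$ by Lemma \ref{structure}(i). If $\rho=2$, then $W/3=2$, and in the remaining case $N_{-1}=3$ we have $N_1=0$, so the $2$-class group is $(\Z/2\Z)^2$ by Lemma \ref{structure}(ii). If $\rho\geq3$, then $W/3\geq2^\rho-1\geq N_{-1}$. This proves the claim.

Averaging \eqref{ineq1} and using \eqref{means} and \eqref{Wmean}, we obtain
\[
\liminf_{X\to\infty}\,\langle\one_{\mathcal{E}}\rangle_{\cF^+(X)}\geq\frac14-\frac16=\frac1{12}.
\]

\begin{remark}\label{tie}
If $\mathcal{E}_1$ is the set of fields with $2$-class group $\Z/2\Z$, the same reasoning gives $N_{-1}\leq\one_{\mathcal{E}_1}+W/2$. The resulting lower bound for the density of $\mathcal{E}_1$ is exactly $1/4-1/4=0$. This is why we cannot separate the two groups in Theorem \ref{thm-real}(i).
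\end{remark}

\subsection{Proof of Theorem \ref{thm-complex}(i)}
Let $\mathcal{D}$ be the set of fields for which $\Z/2\Z$ is a direct factor of $\Cl(K)$. We claim that
\[
N_{-1}\leq\frac52\,\one_{\mathcal{D}}+\frac W{12}.
\]
By Lemma \ref{structure}(i), we may assume that the field lies in $\mathcal{D}$. For $\rho=1,2,3$ the right-hand side equals $5/2$, $3$, $6$, while $N_{-1}$ is at most $1$, $3$, $6$, the last bound coming from Lemma \ref{structure}(iii). For $\rho\geq4$ we have $W/12\geq2^\rho-1$. Averaging gives
\[
\liminf_{X\to\infty}\,\langle\one_{\mathcal{D}}\rangle_{\cF^-(X)}\geq\frac25\Big(\frac12-\frac16\Big)=\frac2{15}.
\]

\subsection{Proof of parts (ii) and (iii) of both theorems}
If $N_1=0$, then by Lemma \ref{structure}(ii) and (iii) the $2$-class group is $(\Z/2\Z)^\rho$ with $\rho\leq2$. By \eqref{means}, the fields with $N_1\geq1$ have upper density at most $1/4$ in the totally real case and at most $1/2$ in the complex case. This proves (ii).

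If $4$ divides the class number and $N_1=0$, then the $2$-class group is $(\Z/2\Z)^2$ and $N_{-1}=3$. Hence
\[
\one_{4\mid\,|\Cl(K)|}\leq N_1+\frac{N_{-1}}3.
\]
The mean of the right-hand side tends to $1/3$ in the totally real case and to $2/3$ in the complex case, which proves (iii). \qed

\subsection{Proof of Corollary \ref{cor-units}}
By \eqref{means}, it suffices to show that $N_1\geq1$ whenever every unit of a totally real cubic field $K$ is totally positive or totally negative. We use the reciprocity argument behind the theorem of Armitage and Fr\"ohlich \cite{AF}, as presented in \cite{DV}.

Let $E^+$ be the group of totally positive units. By assumption $\cO_K^\times=\{\pm1\}\times E^+$, so the image of $E^+$ in $K^\times/K^{\times2}$ has dimension $2$ over $\F_2$. For $\fp\mid2$, let $E_\fp$ be the group of $u\in\cO_\fp^\times$ such that $K_\fp(\sqrt u)/K_\fp$ is unramified. By local class field theory, $E_\fp$ is the radical of the Hilbert symbol on $\cO_\fp^\times$, and its index is $2^{[K_\fp:\Q_2]}$. Thus
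\[
V=\prod_{\fp\mid2}\cO_\fp^\times/E_\fp
\]
is a $3$-dimensional space over $\F_2$, on which the product of the Hilbert symbols is a nondegenerate symmetric form.

Two elements of $E^+$ have trivial Hilbert symbol at every odd prime and every real place. By Hilbert reciprocity, the image of $E^+$ in $V$ is totally isotropic, and so it has dimension at most $1$. Therefore some non-square $u\in E^+$ has trivial image in $V$. The extension $K(\sqrt u)/K$ is then unramified at every place. Its character $\chi$ has $\kappa(\chi)=1$, because $u$ is a unit, and hence $s(\chi)=1$. \qed

\section{The proof of Theorem \ref{thm-symbol}}\label{sec-equi}
Fix a sign, write $\Omega=\Omega^\pm$ and $\gamma=\gamma^\pm$, and put $Y=X^{1/6}$. Since $|\cF^\pm(X)|\asymp Y^5$, we must show that
\[
S(X):=\sum_{(K,\alpha)\in\cF^\pm(X)}\ \sum_{\chi\neq1}s(\chi)=o(Y^5).
\]

\subsection{Reduction to boxes}
We first discard the Galois fields. The pair $(K,\alpha)$ is determined by $(I,J)$, and if $K$ is Galois then $4I^3=J^2+27n^2$ for some integer $n$. For each of the $O(X^{1/3})$ values of $I$, this equation has $O(X^\varepsilon)$ solutions. By the Cauchy--Schwarz inequality and Theorem \ref{second}, these fields contribute $O(X^{1/6+5/12+\varepsilon})=o(Y^5)$ to $S(X)$.

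For $f\in\Z^5$, put $\sigma(f)=s(\chi_f)$ if $f$ is admissible, and $\sigma(f)=0$ otherwise. By Proposition \ref{param},
\[
S(X)=\sum_{f\in\Gamma\backslash(Y\Omega\cap\Z^5)}\sigma(f)+o(Y^5).
\]

Let $\eta>0$. There is an open subset of $\Omega$ which maps injectively onto a subset of full measure of $\Gamma\backslash\Omega$. Inside it we choose a finite disjoint union of boxes $\cC$ with $\vol(\cC)>\gamma-\eta$. The set $Y\cC$ contains $(\vol(\cC)+o(1))Y^5$ irreducible integral forms, and no two of them are equivalent. By Theorem \ref{count}(i), at most $(\eta+o(1))Y^5$ irreducible classes in $Y\Omega$ have no representative in $Y\cC$. Therefore
\begin{equation}\label{reduction}
|S(X)|\leq\Big|\sum_{f\in Y\cC\cap\Z^5}\sigma(f)\Big|+(\eta+o(1))Y^5.
\end{equation}

\subsection{The exceptional forms}
We now choose the parameters $z$ and $k$ of Section \ref{sec-sums}, depending only on $\eta$ and $\cC$. Call $f\in Y\cC\cap\Z^5$ \emph{exceptional} if one of the following holds.
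\begin{enumerate}
\item $f(x,1)$ is not a quartic polynomial with Galois group $S_4$.
\item $f$ is irreducible, and $p^2\mid\Delta(f)$ for some prime $p>z$.
\item Some prime $p>z$ divides both $R(f)$ and $aU(f)$.
\item $p^k\mid R(f)$ for some prime $p\leq z$.
\item Condition (4) fails, and $R^*(f)$ is a perfect square.
\end{enumerate}

There are $o(Y^5)$ forms of type (1), since they make up a thin set. The polynomial $R$ is irreducible over $\Q$, being linear in $d$ with coprime coefficients. It does not divide $aU$, which does not involve $d$. So by Theorem \ref{count}(ii) and Ekedahl's sieve, we may fix $z\geq2$ such that there are at most $(\eta+o(1))Y^5$ forms of each of the types (2) and (3).

The zero set of $R$ has measure zero in $\Z_p^5$ for every $p$. Having fixed $z$, we may therefore fix $k$ such that there are at most $(\eta+o(1))Y^5$ forms of type (4). Finally, if $f$ is of type (5), then $uR(f)$ is a square for some positive or negative divisor $u$ of $P^k$. These forms lie in finitely many thin sets, so there are $o(Y^5)$ of them. In total, at most $(3\eta+o(1))Y^5$ forms are exceptional.

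\subsection{Conclusion}
With $P$ and $M$ as in \eqref{PM}, we define a function $\varphi$ on $(\Z/M\Z)^5$. If a residue class contains an admissible form $f_0$ such that $p^k\nmid R(f_0)$ for all $p\leq z$, we give $\varphi$ the value $\prod_{p\leq z}s_p(f_0)$ on that class. On all other classes we set $\varphi=0$. For such an $f_0$ and $p\leq z$ we have $v_p(4R(f_0)^2)\leq2k<v_p(M)$, so $\varphi$ is well defined by Lemma \ref{small}.

Let $f\in Y\cC\cap\Z^5$ be a form which is not exceptional. It is good, because (3), (4), and (5) fail. We claim that
\begin{equation}\label{model}
\sigma(f)=\varphi(f)\leg{U(f)}{R^*(f)}.
\end{equation}

Suppose first that $f$ is admissible. Then $\varphi(f)=\prod_{p\leq z}s_p(f)$. Since (3) fails, Lemma \ref{large} applies to every prime factor of $R^*$. This gives $\prod_{p>z}s_p(f)=\leg{U}{R^*}$, and \eqref{model} follows.

Suppose next that $f$ is not admissible. It has a real root because it lies in $Y\Omega$, and (1) fails, so $\Z[t]/(g_f)$ must be non-maximal at some prime $p$. Then $p^2\mid\Delta(f)$, and $p\leq z$ because (2) fails. By Dedekind's criterion, maximality at $p$ depends only on $g_f$ modulo $p^2$. As $p^2\mid M$, no form congruent to $f$ modulo $M$ is admissible. Hence both sides of \eqref{model} vanish, and the claim is proved.

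Each side of \eqref{model} is at most $1$ in absolute value wherever it is defined, so
\[
\Big|\sum_{f\in Y\cC\cap\Z^5}\sigma(f)\Big|\leq\Big|\sum_{\substack{f\in Y\cC\cap\Z^5\\ f\ \mathrm{good}}}\varphi(f)\leg{U(f)}{R^*(f)}\Big|+(6\eta+o(1))Y^5.
\]
The sum on the right is $o(Y^5)$, by Proposition \ref{box} applied to each box in $\cC$. Inserting this in \eqref{reduction} gives
\[
\limsup_{X\to\infty}\frac{|S(X)|}{Y^5}\leq7\eta.
\]
Since $\eta>0$ was arbitrary, Theorem \ref{thm-symbol} follows. \qed

\end{document}
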